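# Conjugacy of minimal subshifts is not universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological conjugacy of minimal subshifts is not a universal countable Borel equivalence relation, over $\mathbb Z$ or over any group of subexponential growth. The complexity of conjugacy of minimal $\mathbb Z^d$-subshifts increases strictly with $d$, and the relation is not treeable for $d\ge2$. Over every nonamenable group, conjugacy of free minimal subshifts is universal. We also show that every $\mathbb Z$-subshift has a probability measure invariant under all its automorphisms, and that this fails over $\mathbb Z^2$.

## 1. Introduction

### Previous results

Gao asked three questions about the classification of Cantor minimal systems [B+, Questions 1.6–1.8]. Deka, García-Ramos, Kasprzak, Kunde and Kwietniak [DGKKK] answered the first two by showing that conjugacy and flip conjugacy are not Borel. Dai, Deng, Shi, Wu and Yang [D+] proved that conjugacy is bireducible with isomorphism of countable graphs. So for Cantor systems, minimality does not make classification easier.

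The third question concerns the expansive systems, that is, the minimal subshifts. Their conjugacy is a countable Borel equivalence relation, and Gao asks whether it is universal or hyperfinite. Gao, Jackson and Seward had posed the problem of determining its complexity for free minimal subshifts of each countable group [GJS, Problem 9.4.11]. The following was known.

- Conjugacy of *all* $\mathbb Z^d$-subshifts is universal, for every $d$ [Cl]. So is conjugacy of free subshifts of any group that is not locally finite [GJS].
- Conjugacy of free minimal subshifts of an infinite group is not smooth. It is hyperfinite if the group is locally finite [GJS].
- It is not hyperfinite if the group is residually finite and nonamenable [ST].
- It is amenable or hyperfinite on certain classes of Toeplitz $\mathbb Z$-subshifts [ST, Ka].

Sabok and Tsankov [ST] could not exclude universality even for Toeplitz $\mathbb Z$-subshifts. They asked whether Toeplitz conjugacy is hyperfinite over $\mathbb Z$, and over every residually finite amenable group. To our knowledge, universality had not been decided for any group that is not locally finite.

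### New results

Write $\cong_G$ for conjugacy of minimal $G$-subshifts over finite alphabets, and $E_\infty$ for the universal countable Borel equivalence relation. Write $E\le_w F$ if there is a countable-to-one Borel map sending $E$-equivalent points to $F$-equivalent points. For countable Borel equivalence relations, $E\le_B F$ implies $E\le_w F$. We call $F$ *weakly universal* if $E_\infty\le_w F$.

**Theorem A.** *Let $G$ be a countable group whose finitely generated subgroups have subexponential growth. Then $\cong_G$ is not universal, or even weakly universal.*

*More precisely, let $E$ be the orbit relation of the Bernoulli shift $\Gamma\curvearrowright 2^\Gamma$ of a countable nonamenable group, restricted to an invariant conull Borel set. Then $E\not\le_w{\cong_G}$. The same holds for flip conjugacy of minimal $\mathbb Z$-subshifts.*

Taking $\Gamma$ free shows that not even the universal treeable relation reduces to $\cong_{\mathbb Z}$.

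Topological full groups reduce flip conjugacy of infinite minimal subshifts to isomorphism of finitely generated simple amenable groups. Thomas conjectured that the latter relation is universal; see [Th] and the introduction of [ST]. Theorem A shows that this reduction cannot prove his conjecture.

**Theorem B.** *We have*
$$\cong_{\mathbb Z}\ <_B\ \cong_{\mathbb Z^2}\ <_B\ \cong_{\mathbb Z^3}\ <_B\ \cdots\ <_B\ E_\infty .$$
*Moreover, for $d\ge1$, conjugacy of free binary Toeplitz $\mathbb Z^{d+1}$-subshifts is not weakly reducible to $\cong_{\mathbb Z^d}$. It is not treeable, and hence not hyperfinite.*

This gives a negative answer to the question of Sabok and Tsankov about amenable groups.

**Theorem C.** *For every countable nonamenable group $G$, there is a finite alphabet over which conjugacy of free minimal $G$-subshifts is universal.*

A probability measure on a subshift is *characteristic* if it is invariant under every automorphism. Frisch and Tamuz asked whether every $\mathbb Z$-subshift has one, and proved this for zero entropy [FT]. Further classes were treated in [CK, CCKP]. The entropy considerations behind Theorem B settle the general case.

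**Theorem D.** *Every $\mathbb Z$-subshift has a characteristic measure of maximal entropy. There is a $\mathbb Z^2$-subshift with no characteristic measure.*

We do not decide whether $\cong_{\mathbb Z}$ is hyperfinite. For amenable groups of exponential growth we have only the example in Remark 5.2.

### Method

Distinct minimal subshifts are disjoint. Hence, off a set of small measure, any Borel property of a minimal subshift can be read from *any one* sufficiently large pattern in it. This includes the block codes that lead to its conjugates. A window of radius $O(n)$ therefore describes the conjugates that are $n$ steps away, and we compare this information with what the window can hold.

Several ingredients have precedents. Entropy bounds for Lipschitz actions appear in [Bu]. The use of a commuting action with spectral gap in Lemma 4.1 follows an idea of Popa [Po]. Coding by independent reals in Section 7 is in the spirit of [MSS]. The first half of Theorem D is analogous to the theorem that foliations of zero geometric entropy have invariant transverse measures [GLW].

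### Conventions

A countable group $G$ acts on $\mathbb N^G$ by $(gx)(h)=x(g^{-1}h)$. A *subshift* is a nonempty closed invariant subset of $A^G$ for some finite $A\subseteq\mathbb N$. Other finite alphabets are identified with subsets of $\mathbb N$. The minimal subshifts form a Borel subset of the space of compact subsets of $\mathbb N^G$. A subshift is *free* if all point stabilizers are trivial. It is *Toeplitz* if it is the orbit closure of a configuration in which each entry repeats along a coset of a finite-index subgroup.

A *block code* with finite window $S\subseteq G$ is a map
$$\phi(x)(g)=\Phi\big((x(gs))_{s\in S}\big),$$
where $\Phi:\mathbb N^S\to\mathbb N$ vanishes off a finite set. Thus $\phi(x)|_F$ depends only on $x|_{FS}$. There are countably many block codes, and every conjugacy is the restriction of one. Logarithms are to base $2$.

## 2. Reading a minimal subshift through a window

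Let a countable group $\Gamma$ act in a Borel way on a standard Borel space $Y$, preserving a probability measure $\nu$. Suppose $y\mapsto X_y$ witnesses that the orbit relation is $\le_w{\cong_G}$.

**We may assume that $y\mapsto X_y$ is injective.** By the Lusin–Novikov theorem, there is a Borel $\ell:Y\to\mathbb N$ such that the map is injective on each level set of $\ell$. Rename each symbol $a$ of $X_y$ as $2^{\ell(y)}(2a+1)$. This preserves conjugacy classes and makes the map injective.

For finite $F\subseteq G$, write
$$y\approx_F y'\quad\text{if}\quad x|_F=x'|_F\ \text{ for some }x\in X_y,\ x'\in X_{y'}.$$
This asks for just one common pattern, so the relation need not be transitive.

**Lemma 2.1.** *Let $T\subseteq\Gamma$ be finite, let $\alpha$ be a Borel function on $Y$ with countable range, and let $\varepsilon>0$. There are a Borel set $K$ with $\nu(K)>1-\varepsilon$, a finite alphabet $A$, and a finite symmetric set $S\subseteq G$ containing $e$, such that for all $y,y'\in K$:*

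1. *$X_y\subseteq A^G$;*
2. *if $y\approx_S y'$, then $\alpha(y)=\alpha(y')$;*
3. *if $F\ni e$ is finite and symmetric and $y\approx_{FS}y'$, then $ty\approx_F ty'$ for all $t\in T$.*

*Proof.* Let $c_t(y)$ be the first block code, in a fixed enumeration, that maps $X_y$ onto $X_{ty}$. Put
$$\beta(y)=\big(\text{the alphabet of }X_y,\ \alpha(y),\ (c_t(y))_{t\in T}\big).$$
This is a Borel function with countable range. By injectivity, the families $\{X_y:\beta(y)=b\}$ are Borel and pairwise disjoint. By inner regularity, we can choose compact subfamilies $\mathcal K_1,\dots,\mathcal K_m$, corresponding to distinct values of $\beta$, such that
$$K=\{y:X_y\in\mathcal K_1\cup\dots\cup\mathcal K_m\}$$
has measure greater than $1-\varepsilon$. Only finitely many alphabets occur on $K$, which gives (1).

The sets $Z_i=\bigcup_{X\in\mathcal K_i}X$ are compact. They are pairwise disjoint, because distinct minimal subshifts are disjoint. By compactness there is a finite $S$ such that points in different $Z_i$ have different restrictions to $S$. Enlarge $S$ so that it is symmetric and contains $e$ and the windows of the finitely many codes $c_t(y)$ with $y\in K$, $t\in T$.

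For $y,y'\in K$, the relation $y\approx_S y'$ now implies $\beta(y)=\beta(y')$. This gives (2). If $x,x'$ witness $y\approx_{FS}y'$, then $c_t(y)=c_t(y')$ because $S\subseteq FS$. The images of $x,x'$ under this common code witness $ty\approx_F ty'$. ∎

The lemma also holds for flip conjugacy over $\mathbb Z$. Allow $c_t(y)$ to be a block code followed by reversal, and use the symmetry of $F$ in the last step.

## 3. Proof of Theorem A

Let $\nu$ be the uniform Bernoulli measure, and let $Y\subseteq2^\Gamma$ be invariant, Borel and conull. Suppose that $y\mapsto X_y$ is as in Section 2.

We use nonamenability twice. By Kesten's criterion, there are a finite symmetric $T\subseteq\Gamma$ and $\rho<1$ such that a product of $n$ independent uniform elements of $T$ takes each value with probability at most $\rho^n$. Choose $\lambda$ with $2^\lambda\ge2|T|^2$. Since the Følner condition fails, a large power $D$ of a suitable finite set satisfies
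$$|RD|\ge\lambda|R|\qquad\text{for all finite }R\subseteq\Gamma. \tag{3.1}$$

Choose $\varepsilon>0$ with $1-2\varepsilon>\rho$. Apply Lemma 2.1 with $\alpha(y)=y|_D$ to obtain $K$, $A$ and $S$.

Give $\Gamma$ the edges $\{\gamma,t\gamma\}$ for $t\in T$. For $y\in K$, let $R_n(y)$ be the ball of radius $n$ about $e$ in the subgraph induced on $\{\gamma:\gamma y\in K\}$. For $y\notin K$, let $R_n(y)=\varnothing$. We estimate the mean size of $R_n$ in two ways.

**Lower bound.** Define a self-adjoint operator on $L^2(\nu)$ by
$$Qf=1_K\cdot\frac1{|T|}\sum_{t\in T}(1_Kf)\circ t .$$
For $n\ge1$, the number $\langle Q^n1,1\rangle$ is the probability that the random path $y,\ t_1y,\ \dots,\ t_n\cdots t_1y$ stays in $K$. For even $n$, the spectral theorem and Jensen's inequality give
$$\langle Q^n1,1\rangle\ge\langle Q1,1\rangle^n\ge(1-2\varepsilon)^n.$$
If the path stays in $K$, then $t_n\cdots t_1\in R_n(y)$. For fixed $y$, this has probability at most $\rho^n|R_n(y)|$. Hence, for even $n\ge2$,
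$$\int|R_n|\,d\nu\ \ge\ \Big(\frac{1-2\varepsilon}{\rho}\Big)^n. \tag{3.2}$$

**Upper bound.** Suppose $|R_n(y)|\ge m\ge1$. Breadth-first search gives a subtree $\tau$ rooted at $e$, with $m$ vertices and depth at most $n$, such that $\gamma y\in K$ for every vertex $\gamma$. There are at most $|T|^{2m}$ possible trees, since each is traced by a walk of length $2(m-1)$ from $e$.

Fix such a tree $\tau$ and a pattern $w\in A^{S^{n+1}}$. Let $Y(\tau,w)$ be the set of $y$ such that $w$ occurs in $X_y$ and $\gamma y\in K$ for all $\gamma\in\tau$.

Take $y,y'\in Y(\tau,w)$. Then $y\approx_{S^{n+1}}y'$. Applying Lemma 2.1(3) along the tree gives $\gamma y\approx_{S^{n+1-j}}\gamma y'$ for each vertex $\gamma$ of depth $j$. By Lemma 2.1(2), $\alpha(\gamma y)=\alpha(\gamma y')$ for every vertex. That is, $y$ and $y'$ agree on $\tau^{-1}D$.

By (3.1), $Y(\tau,w)$ therefore lies in a cylinder of measure at most $2^{-\lambda m}$. Summing over $\tau$ and $w$ gives
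$$\nu\{|R_n|\ge m\}\le |A|^{|S^{n+1}|}\,|T|^{2m}\,2^{-\lambda m}\le |A|^{|S^{n+1}|}\,2^{-m}.$$
The left side is also at most $1$. Summing over $m$ gives
$$\int|R_n|\,d\nu\ \le\ |S^{n+1}|\log|A|+2. \tag{3.3}$$

The subgroup generated by $S$ has subexponential growth, so (3.2) and (3.3) are incompatible for large $n$. The proof for flip conjugacy is identical. ∎

## 4. An obstruction in dimension $d$

Let $Y_d=(\mathbb F_2^3)^{\mathbb Z^d}$, with Haar measure $\nu$. Let $\Lambda=\mathrm{SL}_3(\mathbb F_2[u])$ act on $Y_d$ by matrix multiplication, where $u$ acts as the shift in the first direction. This is an action by linear cellular automata. It preserves $\nu$ and commutes with the shifts. Let $\mathcal R_d$ be the orbit relation of $\Lambda\times\mathbb Z^d$ on $Y_d$.

We need three facts.

- The group $\Lambda$ has property (T), being a lattice in $\mathrm{SL}_3(\mathbb F_2((u^{-1})))$ [BHV, Chapter 1].
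- Its action is ergodic. Indeed, the elementary matrices give every nonzero element of the dual group $\mathbb F_2[\mathbb Z^d]^3$ an infinite orbit.
- Its action is essentially free. If $\lambda\ne1$, a nonzero row of $\lambda-1$ defines a continuous homomorphism of $Y_d$ onto $\mathbb F_2^{\mathbb Z^d}$. Its kernel is null and contains the fixed points of $\lambda$.

By the first two facts, there is a finite list $\lambda_1,\dots,\lambda_q\in\Lambda$ such that
$$\Big\|\frac1q\sum_i f\circ\lambda_i\Big\|_2\le\frac18\|f\|_2\qquad\text{whenever }\int f\,d\nu=0. \tag{4.1}$$

We will show that $\mathcal R_d\not\le_w{\cong_{\mathbb Z^d}}$. Suppose otherwise, and take $y\mapsto X_y$ as in Section 2. Put $B_n=[-n,n]^d\cap\mathbb Z^d$, and write $\approx_n$ for $\approx_{B_n}$.

Say that $\gamma\in\Lambda\times\mathbb Z^d$ has *loss at most $L$ on $K$* if
$$y\approx_{n+L}y'\ \Longrightarrow\ \gamma y\approx_n\gamma y'\qquad(y,y'\in K,\ n\ge0).$$
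Let $L_\varepsilon(\gamma)$ be the least integer $L\ge0$ for which this holds on some Borel set of measure at least $1-\varepsilon$. It is finite by Lemma 2.1. Since the action preserves $\nu$,
$$L_{2\varepsilon}(\gamma\delta)\le L_\varepsilon(\gamma)+L_\varepsilon(\delta). \tag{4.2}$$
The exceptional set grows under composition. The spectral gap lets us shrink it again at a bounded cost.

**Lemma 4.1.** *For $0<\varepsilon\le1/8$ there is an integer $C\ge1$ such that $L_\varepsilon(h)\le C\|h\|_1$ for all $h\in\mathbb Z^d$.*

*Proof.* Choose $C_0$ and a set $K_0$ of measure at least $1-\varepsilon/(2q+2)$ on which every $\lambda_i^{\pm1}$ has loss at most $C_0$. We claim that
$$L_\varepsilon(h)\le L_{2\varepsilon}(h)+2C_0\qquad(h\in\mathbb Z^d). \tag{4.3}$$

Suppose $h$ has loss at most $L$ on $K$, where $\nu(K)\ge1-2\varepsilon$. Let $p(y)$ be the proportion of indices $i$ with $\lambda_iy\notin K$. The mean of $p$ is at most $2\varepsilon\le1/4$. By (4.1), its variance is at most $2\varepsilon/64$. Chebyshev's inequality gives $\nu\{p\ge1/2\}\le\varepsilon/2$. Hence
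$$K'=\{y\in K_0:\ p(y)<1/2,\ \ h\lambda_iy\in K_0\text{ for all }i\}$$
has measure at least $1-\varepsilon$.

For any $y,y'\in K'$, there is one index $i$ with both $\lambda_iy$ and $\lambda_iy'$ in $K$. Apply $\lambda_i$, then $h$, then $\lambda_i^{-1}$ to this pair. The losses are at most $C_0$, $L$ and $C_0$. Since $\lambda_i^{-1}h\lambda_i=h$, this proves (4.3).

By (4.2) and (4.3), $L_\varepsilon(h+h')\le L_\varepsilon(h)+L_\varepsilon(h')+2C_0$. The lemma follows by writing $h$ as a sum of signed unit vectors. ∎

The next lemma is a form of the affinity of entropy.

**Lemma 4.2.** *Let $y\mapsto\mu_y$ be a measurable family of shift-invariant probability measures on $A^{\mathbb Z^d}$, with $A$ finite. Sample $y$ from $\nu$ and then $x$ from $\mu_y$, and put $W_n=x|_{B_n}$. Then the mutual information satisfies $I(y;W_n)=o(n^d)$.*

*Proof.* Fix $m$. Choose a finite partition $\xi$ of the space of $y$'s such that $H(W_m\mid\xi)\le H(W_m\mid y)+1$. Conditional on each atom of $\xi$, the law of $x$ is shift-invariant. Covering $B_n$ by translates of $B_m$ therefore gives
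$$H(W_n)\le H(\xi)+\Big\lceil\frac{2n+1}{2m+1}\Big\rceil^d\big(H(W_m\mid y)+1\big).$$
Divide by $|B_n|$, let $n\to\infty$, and then let $m\to\infty$. We obtain
$$\limsup_n\frac{H(W_n)}{|B_n|}\le\liminf_m\frac{H(W_m\mid y)}{|B_m|}.$$
Since $I(y;W_n)=H(W_n)-H(W_n\mid y)\ge0$, the lemma follows. ∎

**Proposition 4.3.** *$\mathcal R_d\not\le_w{\cong_{\mathbb Z^d}}$.*

*Proof.* Continue with the supposed map $y\mapsto X_y$, and set $\varepsilon=1/30$. Let $\alpha(y)$ be the first component of $y(0)$. The bits $\alpha(hy)$, $h\in\mathbb Z^d$, are independent and fair. Apply Lemma 2.1 to $\alpha$ to obtain $K$, $A$ and $S$, and choose $N$ with $S\subseteq B_N$.

For $y\in K$, choose an invariant probability measure $\mu_y$ on $X_y$. The choice can be made Borel, since the possible choices form a Borel set with nonempty compact sections. For $y\notin K$, let $\mu_y$ be a fixed invariant measure on $A^{\mathbb Z^d}$. Define $W_n$ as in Lemma 4.2.

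Let $r\ge1$ and $n=N+Cdr$, with $C$ from Lemma 4.1. Each $h\in B_r$ has loss at most $Cdr$ on a set of measure at least $1-\varepsilon$. Intersect that set with $K\cap h^{-1}K$ to obtain $K_h$, of measure at least $9/10$. For $y,y'\in K_h$,
$$y\approx_n y'\ \Longrightarrow\ hy\approx_N hy'\ \Longrightarrow\ \alpha(hy)=\alpha(hy').$$

So on the event $y\in K_h$, the bit $\alpha(hy)$ is a function of $W_n$. Fano's inequality gives $H(\alpha(hy)\mid W_n)\le H(\tfrac1{10},\tfrac9{10})<\tfrac12$. Therefore
$$I(y;W_n)\ \ge\ |B_r|-\sum_{h\in B_r}H(\alpha(hy)\mid W_n)\ \ge\ \tfrac12|B_r|.$$
Since $n=O(r)$, this contradicts Lemma 4.2. ∎

## 5. Storing a configuration in a minimal subshift

All our lower bounds use one construction. Let $\Gamma$ be a group with a finite symmetric generating set $T$, acting on a countable set $V$ with a base point $v_0$. Write $[k]=\{1,\dots,k\}$.

A *memory for $V$ over $G$* consists of a minimal compact Hausdorff $G$-flow $Z$ and pairwise disjoint nonempty clopen sets $U_v\subseteq Z\times[k]$, $v\in V$, such that the following holds for some finite $S\subseteq G$.

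> **(M)** If $(z,i)\in U_v$ and $t\in T$, then $(s^{-1}z,j)\in U_{tv}$ for some $(s,j)\in S\times[k]$.

Fix a memory and a continuous finite-valued function $\psi$ on $Z$. We take $\psi$ constant except in Section 7. The boundary of the open set $\bigcup_vU_v$ is nowhere dense. By Baire's theorem, choose $z_0\in Z$ such that $Gz_0\times[k]$ misses this boundary.

Call $(g,i)\in G\times[k]$ a *cell* at the site $g$. It has *address* $v$ if $(g^{-1}z_0,i)\in U_v$. A cell has at most one address.

Let $A$ be finite and $y\in A^V$. Define a configuration $x_y$ on $G$ as follows. The symbol $x_y(g)$ records $\psi(g^{-1}z_0)$ and which cells at $g$ have an address. For each cell $(g,i)$ with an address $v$, it also records:

- the *content* $y(v)$;
- a *mark*, if $v=v_0$;
- for each $t\in T$, a *pointer*: the first $(s,j)\in S\times[k]$, in a fixed order, such that $(gs,j)$ has address $tv$.

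The address itself is not recorded, so the alphabet is finite. Let $X_y$ be the orbit closure of $x_y$, and let $\Omega$ be the closure of $\bigcup_yX_y$.

Call $\Theta:A^V\to A^V$ *local* if there are a finite $F\subseteq\Gamma$ and a function $\theta$ such that
$$(\Theta y)(v)=\theta\big((y(\gamma v))_{\gamma\in F},\ (y(\gamma v_0))_{\gamma\in F}\big).$$

**Lemma 5.1.**

1. *Each $X_y$ is minimal, and $y\mapsto X_y$ is Borel. If $Z$ is an odometer, then $X_y$ is Toeplitz.*
2. *For each local $\Theta$ there is a block code $\widehat\Theta$ with $\widehat\Theta(x_y)=x_{\Theta y}$ for all $y$. If $y$ and $y'$ are images of each other under local maps, then $X_y$ and $X_{y'}$ are conjugate.*
3. *If $\Gamma$ is transitive on $V$, there is a continuous shift-invariant map $\mathrm{read}:\Omega\to A^V$ that equals $y$ on $X_y$. In particular, $y\mapsto X_y$ is injective.*

*Proof.* (1) The definition has the form $x_y(g)=\chi_y(g^{-1}z_0)$ for a function $\chi_y$ on $Z$. Since the $U_v$ are clopen, our choice of $z_0$ makes $\chi_y$ constant near each point of $Gz_0$. So for each finite $F\subseteq G$ there is a neighborhood $O$ of $z_0$ such that
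$$g^{-1}z_0\in O\ \Longrightarrow\ (g^{-1}x_y)|_F=x_y|_F.$$
As $Z$ is minimal, $x_y$ is uniformly recurrent, and $X_y$ is minimal. In an odometer, the return times of $z_0$ to $O$ contain a finite-index subgroup, which gives the Toeplitz property. Finally, the occurrence of a given pattern in $x_y$ is an open condition on $y$. Hence $y\mapsto X_y$ is Borel.

(2) From a cell with address $v$, following the pointers along a fixed word for $\gamma$ leads to a cell with content $y(\gamma v)$. By minimality of $Z$, there is a finite $S_0\subseteq G$ such that every set $gS_0\times[k]$ contains a marked cell. Following pointers from that cell gives $y(\gamma v_0)$.

Thus a block code can compute the new contents while keeping all other data. The composite of the codes for $y\mapsto y'$ and $y'\mapsto y$ fixes $x_y$, so it is the identity on $X_y$. The same holds in the other order.

(3) By the procedure in (2), each $y(v)$ is a fixed function of a fixed finite window of any translate of $x_y$. These functions define a continuous map on $\Omega$. It is shift-invariant on a dense invariant set, hence everywhere. ∎

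**Remark 5.2.** Subexponential growth cannot be replaced by amenability in Theorem A. Let $\Gamma$ be the free product of three groups of order two, with generating involutions $T=\{t_1,t_2,t_3\}$. Its shift relation on $2^\Gamma$ is universal, because $\Gamma$ contains a nonabelian free group [DJK].

The lamplighter group $G=(\mathbb Z/4)\wr\mathbb Z$ acts minimally on $(T\cup\{*\})^{\mathbb Z}$. For a reduced word $\gamma$, let $U_\gamma$ be the cylinder of the word $\gamma*$ starting at coordinate $0$. These sets form a memory for $V=\Gamma$ with $k=1$. The shifts of $2^\Gamma$ are local, so $\cong_G$ is weakly universal.

## 6. Proof of Theorem B

We construct a memory for $\mathbb Z^d$ over $\mathbb Z^{d+1}$, using a version of the familiar H-tree layout. Distances are in the supremum norm.

**Lemma 6.1.** *There are nonempty sets $D_v\subseteq\mathbb Z^{d+1}$, $v\in\mathbb Z^d$, such that:*

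1. *each $D_v$ is invariant under $2^m\mathbb Z^{d+1}$ for some $m$, but no nonzero vector is a period of all of them;*
2. *if $v,v'$ are adjacent, then $D_v,D_{v'}$ are at Hausdorff distance at most $2$;*
3. *each point belongs to at most $4^d\,d!$ of the sets.*

*Proof.* For $n\ge1$ with $2^k\le n\le2^{k+1}$, put
$$Q_n=\{n,-n\}+2^{k+2}\mathbb Z.$$
The two definitions at a power of $2$ agree: $Q_{2^k}$ is the set of integers of $2$-adic valuation $k$. We have the following.

- $Q_n$ and $Q_{n+1}$ are at Hausdorff distance at most $1$.
- Any $n$ consecutive integers contain at most two points of $Q_n$.
- For fixed $k$, the sets $Q_n$ with $2^k\le n<2^{k+1}$ are disjoint.

Define $P_0,P_1,\ldots\subseteq\mathbb Z^2$ by listing, for $k=0,1,2,\ldots$ in turn, first the sets
$$Q_n\times Q_{2^k}\qquad(n=2^k,\dots,2^{k+1}-1)$$
and then the sets
$$Q_{2^{k+1}}\times Q_n\qquad(n=2^k,\dots,2^{k+1}-1).$$
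Consecutive sets are at Hausdorff distance at most $1$. A point lies in at most one set of each of the two types, since the valuation of one coordinate determines $k$ and the other coordinate then determines $n$.

For $v\in\mathbb Z^d$, list the absolute values of its coordinates in order as $w_1\le\dots\le w_{d-1}\le j$. Set
$$D_v=(w_1+Q_{j+1})\times\dots\times(w_{d-1}+Q_{j+1})\times P_j.$$

Passing to an adjacent $v$ changes each of $w_1,\dots,w_{d-1},j$ by at most $1$. This gives (2). A point of $D_v$ leaves at most two choices for $j$, and then at most two for each $w_i\in[0,j]$. Each sorted list comes from at most $2^dd!$ vectors. This gives (3).

The periodicity in (1) is clear. In each coordinate, a translate of $Q_{2^k}$ occurs as a factor for every $k$. So a common period is divisible by every power of $2$, and is zero. ∎

Let $Z=\mathbb Z_2^{d+1}$ be the $2$-adic odometer. The closures $\overline{D_v}$ in $Z$ are clopen and satisfy the same overlap bound. Enumerate $\mathbb Z^d$, and put $(z,i)\in U_v$ if $v$ is the $i$th vector with $z\in\overline{D_v}$. The $U_v$ are disjoint nonempty clopen subsets of $Z\times[4^dd!]$, and Lemma 6.1(2) gives (M). So they form a memory for $V=\Gamma=\mathbb Z^d$, with $v_0=0$.

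The resulting Toeplitz subshifts $X_y$ are free. Indeed, a cell has address $v$ exactly when following the pointers for $-v$ leads to a marked cell. Hence a block code maps every point of $X_y$ to the indicator function of a translate of the periodic set $D_v$. A period of that point is then a period of every $D_v$.

Cellular automata on $Y_d$ are local. By Lemma 5.1, $y\mapsto X_y$ is an injective Borel homomorphism from $\mathcal R_d$ to conjugacy of free Toeplitz $\mathbb Z^{d+1}$-subshifts.

To make the alphabet binary, replace the symbols by distinct binary cubes of one large size. Each cube has zeros on its boundary and exactly one pair of adjacent ones, in a fixed position. The grid of cubes can then be recognized locally. So the substitution is injective on subshifts, takes conjugate subshifts to conjugate subshifts, and preserves freeness and the Toeplitz property.

By Proposition 4.3, conjugacy of free binary Toeplitz $\mathbb Z^{d+1}$-subshifts is therefore not weakly reducible to $\cong_{\mathbb Z^d}$. On the other hand, extending configurations constantly in the last direction reduces $\cong_{\mathbb Z^d}$ to $\cong_{\mathbb Z^{d+1}}$. This proves the strict chain.

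Finally, treeability passes to Borel restrictions and Borel subrelations [JKL, Section 3]. If this Toeplitz conjugacy relation were treeable, the orbit relation of $\Lambda$ on $Y_d$ would be too. But an essentially free ergodic probability-preserving action of an infinite group with property (T) is not treeable [AS]. ∎

## 7. Proof of Theorem C

Let $G$ be nonamenable. Let $\Gamma$ and $T=\{t_1,t_2,t_3\}$ be as in Remark 5.2. We reduce the shift relation on $2^\Gamma$ to conjugacy of free minimal $G$-subshifts.

### Step 1: a proximal system of addresses

Let $Z_0$ be the Furstenberg boundary of $G$. It is minimal and proximal, and it has no invariant probability measure because $G$ is nonamenable [Gl]. It is extremally disconnected [BKKO], hence zero-dimensional.

We use Tarski's theorem [Wa, Theorem 9.1]. It says that if an element $a$ of a commutative monoid satisfies $(k+1)a\not\le ka$ for all $k$, then some additive map to $[0,\infty]$ sends $a$ to $1$.

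Apply it to the monoid of compact open subsets of $Z_0\times\mathbb N$ modulo clopen $G$-equidecomposability, with $a$ the class of one copy of $Z_0$. Such an additive map would give an invariant probability measure on $Z_0$. Hence $(k+1)a\le ka$ for some $k\ge1$, and by iteration $8ka\le ka$.

Put $C=Z_0\times[k]$, and let $\Sigma=(T\times\{0,1\})\cup\{\#,*\}$, a set of eight letters. We obtain injections $f_\sigma:C\to C$, $\sigma\in\Sigma$, with disjoint ranges. Each has the form $(z,i)\mapsto(gz,j)$ on every piece of a finite clopen partition. For a word $w=\sigma_1\cdots\sigma_m$, put
$$C_w=f_{\sigma_1}\circ\cdots\circ f_{\sigma_m}(C).$$
These sets are nonempty and clopen. Two of them are disjoint unless one word is a prefix of the other.

Define a continuous finite-valued function $\psi_0$ on $Z_0$ as follows. For each $i$, it records whether $(z,i)$ lies in the range of some $f_\sigma$. If so, it records $\sigma$ and a pair $(s,j)$ with $f_\sigma^{-1}(z,i)=(s^{-1}z,j)$.

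Let $\mathcal B$ be the subshift consisting of the configurations $b_z(g)=\psi_0(g^{-1}z)$. It is a factor of $Z_0$, so it is minimal and proximal.

In $b\in\mathcal B$, start at a cell $(g,i)$, read $\sigma$, move to $(gs,j)$, and continue as long as possible. Call the resulting finite or infinite word the *itinerary* of the cell. In $b_z$, the itinerary of $(g,i)$ begins with $w$ exactly when $(g^{-1}z,i)\in C_w$. This is a clopen condition on $b_z$.

### Step 2: the memory

By compactness, choose integers $m_0<m_1<\cdots$, indices $i_n\in[k]$, and points $b^{(n)}\to\omega$ in $\mathcal B$ such that the itinerary of $(e,i_n)$ in $b^{(n)}$ begins with $\#^{m_n}*$.

Say that an infinite word over $T\times\{0,1\}$ has *slope* $\eta$ if the averages of its second components converge to $\eta$. There are only countably many cells. So we can choose $\eta\in(0,1)$ that is not the slope of any itinerary in $\omega$.

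Put $\kappa_m=\lfloor m\eta\rfloor-\lfloor(m-1)\eta\rfloor$. For a reduced word $\gamma=s_m\cdots s_1$ in $\Gamma$, set
$$\iota(\gamma)=(s_m,\kappa_m)\cdots(s_1,\kappa_1).$$
Any $\ell$ consecutive terms $\kappa_m$ sum to within $1$ of $\ell\eta$. Hence every infinite word that is a limit of words $\iota(\gamma)$ has slope $\eta$.

Take a free $G$-subshift $X_0$, which exists by [GJS], and a minimal subflow $Z\subseteq Z_0\times X_0$. Put $\psi(z,x)=(\psi_0(z),x(e))$. Let $\Gamma$ act on $V=\Gamma\times\mathbb N$ by left multiplication in the first coordinate, and let $U_{(\gamma,n)}$ be the preimage in $Z\times[k]$ of
$$C_{\iota(\gamma)\#^{m_n}*}.$$
These words are distinct and contain $*$ only at the end, so the sets are disjoint. The word $\iota(t\gamma)$ arises from $\iota(\gamma)$ by adding or deleting a first letter, so (M) holds.

Section 5 now gives minimal subshifts $X_p$, $p\in2^V$, over one finite alphabet. They map equivariantly to $X_0$, so they are free. They also have an equivariant projection $\pi$ to $\mathcal B$, and $b=\pi(x_p)$ does not depend on $p$.

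Since $\mathcal B$ is minimal, we can choose $g_n\in G$ with $g_n^{-1}b$ so close to $b^{(n)}$ that
$$g_n^{-1}b\to\omega\qquad\text{and}\qquad(g_n,i_n)\text{ has address }(e,n).$$

**Claim.** *For fixed $(s,j)\in G\times[k]$, only finitely many $\gamma$ occur as first coordinates of addresses of the cells $(g_ns,j)$, $n\in\mathbb N$.*

Suppose not. Then along a subsequence, the itinerary of $(s,j)$ in $g_n^{-1}b$ begins with $\iota(\gamma_n)$, where $|\gamma_n|\to\infty$. Along a further subsequence, these words converge to an infinite word of slope $\eta$. That word is the itinerary of $(s,j)$ in $\omega$, contrary to the choice of $\eta$. This proves the claim.

### Step 3: the reduction

For a block code $\phi$ and $p\in2^V$, consider the sequence whose $n$th term is the content of the cell $(g_n,i_n)$ in $\phi(x_p)$. Take the term to be $0$ if the symbol there records no such content. Apply the claim to each $s$ in the window of $\phi$. It shows that this sequence equals
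$$\Phi_\phi\big((p(\gamma,\cdot))_{\gamma\in F_\phi}\big)$$
for a finite $F_\phi\subseteq\Gamma$ and a continuous map $\Phi_\phi:(2^{\mathbb N})^{F_\phi}\to2^{\mathbb N}$, both independent of $p$.

Consider the maps $\Phi_\phi$ and all maps obtained from them by identifying variables. There are countably many, and their graphs are nowhere dense. By Mycielski's theorem [Ke, 19.1], there is a Cantor set $M\subseteq2^{\mathbb N}$ such that no $a\in M$ is a value of any $\Phi_\phi$ at arguments from $M\setminus\{a\}$.

Fix a homeomorphism $r:2^\Gamma\to M$. For $y\in2^\Gamma$, define $p_y\in2^V$ by
$$p_y(\gamma,n)=r(\gamma^{-1}y)(n).$$
We show that the Borel map $y\mapsto X_{p_y}$ is a reduction.

For $t\in T$ we have $p_{ty}(v)=p_y(tv)$. So Lemma 5.1(2) shows that points in the same $\Gamma$-orbit give conjugate subshifts.

Conversely, suppose a block code $\phi$ conjugates $X_{p_y}$ to $X_{p_{y'}}$. The set
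$$\{(\pi x,\pi\phi x):x\in X_{p_y}\}$$
is a minimal subset of $\mathcal B\times\mathcal B$. By proximality it meets the diagonal, so it is contained in the diagonal. Thus $\pi\phi(x_{p_y})=b$.

In $x_{p_{y'}}$, every cell whose itinerary begins with $\#^{m_n}*$ has content $r(y')(n)$. This condition is closed and shift-invariant, so it also holds in $\phi(x_{p_y})$. Applying it to the cells $(g_n,i_n)$ gives
$$r(y')=\Phi_\phi\big((r(\gamma^{-1}y))_{\gamma\in F_\phi}\big).$$
By the choice of $M$, we have $r(y')=r(\gamma^{-1}y)$ for some $\gamma$. Hence $y'\in\Gamma y$. ∎

## 8. Proof of Theorem D

**Proposition 8.1.** *Let $X$ be a $\mathbb Z$-subshift, and let $T\subseteq\operatorname{Aut}(X)$ be finite and nonempty. If a shift-invariant probability measure $\mu$ on $X$ satisfies $\mu=\frac1{|T|}\sum_{t\in T}t\mu$, then $t\mu=\mu$ for every $t\in T$.*

*Proof.* For shift-invariant measures, let $H_m$ and $D_m(\cdot\,\|\,\cdot)$ denote the entropy and relative entropy of their marginals on $m$ consecutive coordinates. Choose $R\ge1$ such that every $t^{-1}$, $t\in T$, has window $[-R,R]$. Fix $N\ge1$ and put
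$$\delta=\frac1{|T|}\sum_tD_N(t\mu\,\|\,\mu).$$

Let $n\ge1$ and $m=N+2nR$, and let $g$ be a product of at most $n$ elements of $T$. The measure $g\mu$ is the average of the measures $gt\mu$. Therefore
$$H_m(g\mu)-\frac1{|T|}\sum_tH_m(gt\mu)=\frac1{|T|}\sum_tD_m(gt\mu\,\|\,g\mu)\ \ge\ \delta. \tag{8.1}$$
The last step is the data processing inequality: a word of length $m$ in $x$ determines a word of length $N$ in $g^{-1}x$.

Let $a_j$ be the average of $H_m(t_1\cdots t_j\mu)$ over $(t_1,\dots,t_j)\in T^j$. By (8.1), $a_j-a_{j+1}\ge\delta$ for $j<n$. Automorphisms preserve the entropy $h$ of the shift, so $a_n\ge m\,h(\mu)$. Hence
$$n\delta\le a_0-a_n\le H_m(\mu)-m\,h(\mu)=o(n).$$
Thus $\delta=0$. So $t\mu$ and $\mu$ have the same marginals of length $N$, for every $N$. ∎

**Dimension one.** The measures of maximal entropy on $X$ form a nonempty compact convex set that is invariant under $\operatorname{Aut}(X)$. For each finite nonempty $T\subseteq\operatorname{Aut}(X)$, the continuous affine map $\mu\mapsto\frac1{|T|}\sum_tt\mu$ has a fixed point in this set. By Proposition 8.1, that measure is fixed by every $t\in T$. By compactness, some measure of maximal entropy is fixed by all of $\operatorname{Aut}(X)$.

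**Dimension two.** Use the memory for $\mathbb Z$ over $\mathbb Z^2$ from Section 6, with $A=\{t_1,t_2,t_3,\square\}$. Let $Y\subseteq A^{\mathbb Z}$ be the closed set of $y$ such that $y(v)=\square$ exactly for $v<0$, and $y(v)\ne y(v+1)$ for $v\ge0$. Identify $y$ with the infinite word $y(0)y(1)\cdots$.

Let $\Theta_i$ delete the first letter of this word if it is $t_i$, and prefix $t_i$ otherwise. This is an involution of $Y$. It is the restriction of a local map, since $(\Theta_iy)(v)$ is a fixed function of $y(v-1)$, $y(v)$, $y(v+1)$ and $y(0)$.

Let $X$ be the closure of $\bigcup_{y\in Y}X_y$. By Lemma 5.1, each $\widehat\Theta_i$ is an involutive automorphism of $X$, and $\mathrm{read}:X\to Y$ satisfies $\mathrm{read}\circ\widehat\Theta_i=\Theta_i\circ\mathrm{read}$. A characteristic measure on $X$ would push forward to a probability measure on $Y$ invariant under all three $\Theta_i$.

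But $\Theta_i$ exchanges $\{y:y(0)=t_i\}$ with its complement. So these three disjoint sets would each have measure $1/2$, which is impossible. ∎
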